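\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathbb E}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Weak type maximal inequalities on free groups]{Noncommutative weak type maximal inequalities associated with Poisson semigroups on free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the pointwise summability of integrable Fourier series on free groups. Let $\mathbb F$ be a free group of finite or countable rank, and let
\[
P_t\lambda(g)=e^{-t|g|}\lambda(g),\qquad g\in\mathbb F,\ t>0,
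\]
be the Poisson semigroup on its von Neumann algebra. We prove that $(P_t)_{t>0}$ is of weak type $(1,1)$ with a universal constant. Hence $P_tx\to x$ bilaterally almost uniformly for every $x\in L_1$, which solves a problem stated by Conde-Alonso, Gonz\'alez-P\'erez and Parcet. The same holds for smooth radial means, for Coxeter groups and right-angled Artin groups, and for the free Ornstein--Uhlenbeck semigroup. The proof dominates the means by Markov operators acting outside the group algebra, and returns to the group algebra through a noncommutative selection argument.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the pointwise convergence of noncommutative Fourier series at the endpoint $L_1$. By Fatou's theorem, the Poisson integrals of an integrable function on the circle converge to it almost everywhere. If the dual group $\mathbb Z$ is replaced by a free group $\mathbb F$, functions become operators affiliated with the group von Neumann algebra $\mathcal L\mathbb F$. Haagerup \cite{Ha} discovered that the Poisson means $P_t\lambda(g)=e^{-t|g|}\lambda(g)$ remain completely positive. Junge and Xu \cite{JX} deduced from their noncommutative version of Stein's maximal theorem that $P_tx\to x$ bilaterally almost uniformly for $x\in L_p(\mathcal L\mathbb F)$, $1<p<\infty$. Their maximal theorem has been extended in several directions \cite{LMX,PR}, and Hong, Wang and Wang \cite{HWW} treated many other summation methods, again for $p>1$.

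The case $p=1$ is of a different nature. Yeadon's weak type inequality \cite{Ye} controls the ergodic averages of a semigroup but not the semigroup itself, and Stein's theorem fails on $L_1$ even for commutative selfadjoint Markov operators \cite{Or}. On the circle one can subordinate $P_t$ to the heat semigroup. This is not possible on $\mathbb F_2$, where $|g|^2$ is not conditionally negative. Extrapolation gives convergence in $L\log^2L$ (see \cite{Hu,CGP}). Conde-Alonso, Gonz\'alez-P\'erez and Parcet \cite{CGP} stated as an open problem the determination of the largest class in $L_1(\mathcal L\mathbb F_2)$ on which convergence holds, and they added to $L\log^2L$ the part of $L_1$ spanned by words without sign changes. To our knowledge this is the best previous result. We show that the class is all of $L_1$.

\begin{thm}\label{thm:free}
Let $\mathbb F$ be a free group of finite or countable rank. There is a universal constant $C$ such that for every $x\in L_1(\mathcal L\mathbb F)$ and $\alpha>0$, some projection $q\in\mathcal L\mathbb F$ satisfies
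\[
\tau(1-q)\le \frac{C}{\alpha}\|x\|_1,\qquad \sup_{t>0}\|qP_t(x)q\|_\infty\le\alpha .
\]
Moreover, $P_tx\to x$ bilaterally almost uniformly as $t\to0$.
\end{thm}

The terminology is recalled in Section \ref{sec:prelim}. The theorem is a particular case of a result on more general groups and means. We say that a function $\psi$ on a countable group $G$ has \emph{tree rank at most $D$} if there are simplicial trees $X_1,\dots,X_D$ and a map $\iota:G\to X_1\times\dots\times X_D$ such that
\begin{equation}\label{eq:rank}
d(\iota(a),\iota(b))=\psi(ab^{-1}),\qquad a,b\in G,
\end{equation}
where $d$ is the sum of the tree metrics. We consider symbols of the form
\begin{equation}\label{eq:symbol}
m(u)=\int_{\mathbb R}e^{-(1+i\theta)u}\,d\nu(\theta)\quad(u\ge0),\qquad
|\nu|([v-1,v+1])\le \frac{K}{(1+|v|)^{3D+2}}\quad(v\in\mathbb R),
\end{equation}
where $\nu$ is a complex measure.

\begin{thm}\label{thm:main}
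Let $\psi$ have tree rank at most $D$, and let $m$ satisfy \eqref{eq:symbol}. Then the Fourier multipliers
\[
T_t\lambda(g)=m(t\psi(g))\lambda(g),\qquad g\in G,\ t>0,
\]
are bounded on $L_1(\mathcal LG)$, and $(T_t)_{t>0}$ is of weak type $(1,1)$ with constant $C_DK$, where $C_D$ depends only on $D$. For every $x\in L_1(\mathcal LG)$ we have $T_tx\to m(0)x$ bilaterally almost uniformly as $t\to0$.
\end{thm}

Theorem \ref{thm:free} is the case $D=1$, $\nu=\delta_0$. Theorem \ref{thm:main} also covers the word lengths of finitely generated Coxeter groups and right-angled Artin groups, as well as Bochner--Riesz means of order $\delta\ge3D+1$. Since the constant does not depend on the rank of the free group, we further obtain a dimension-free inequality for the free Ornstein--Uhlenbeck semigroup (Theorem \ref{thm:OU}).

Our starting point is the idea of Hong, Liao and Wang \cite{HLW} that a covering lemma can be replaced by domination, in the operator order, by martingales or by averages of Markov operators. We use both forms of domination. The proof has three parts.

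(i) \emph{Domination by Markov operators on a larger algebra.} On $B(\ell_2(G))$ the Poisson semigroup extends to a two-parameter Markov semigroup $(\Phi_z)_{\re z\ge0}$ of Schur multipliers. By subharmonicity, $\pm T_t$ is dominated by an average of this semigroup (Proposition \ref{prop:dom}). However, $\Phi_z$ does not in general preserve $\mathcal LG$, so Yeadon's inequality cannot be applied as it is in \cite{HLW}.

(ii) \emph{Majorants in the group algebra.} For positive $h\in\mathcal LG$, the operator $\Phi_z(h)$ has a majorant in $\mathcal LG$ whose trace is controlled by $\tau(h)$ (Proposition \ref{prop:maj}). The geometric input is the computation behind the uniformly bounded representations of Pytlik and Szwarc \cite{PS} (see also \cite{Va,Ja}). The majorant comes from the Hahn--Banach theorem, in the spirit of Rubio de Francia \cite{RdF}.

(iii) \emph{A selection principle.} Theorem \ref{thm:select} shows that such majorants suffice for a weak type inequality. Projections are selected from large scales to small ones, as in the covering arguments of Vitali and Lindenstrauss \cite{Li}. Their overlap is measured by a resolvent, a device suggested by the barrier method of \cite{BSS}. The proof is completed by a martingale domination.

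The paper is arranged as follows. Section \ref{sec:prelim} contains notation and examples. The selection principle is proved in Section \ref{sec:select}. In Section \ref{sec:max} we verify its hypotheses and obtain the maximal inequality for polynomials. Section \ref{sec:conv} completes the proofs and treats the free Ornstein--Uhlenbeck semigroup.

\section{Preliminaries}\label{sec:prelim}

\subsection{Noncommutative $L_1$-spaces and weak type inequalities}
Let $\M$ be a von Neumann algebra with a normal faithful tracial state $\tau$, and let $L_p(\M)$ be the associated $L_p$-spaces. An unadorned norm is the operator norm. We often use that $\tau(1-\bigwedge_i q_i)\le\sum_i\tau(1-q_i)$ for projections $q_i$, and that the left and right supports of an operator have the same trace.

\begin{defn}
A family $(T_i)$ of linear maps on $L_1(\M)$ is of \emph{weak type $(1,1)$ with constant $C$} if for all $x\in L_1(\M)$ and $\alpha>0$ there is a projection $q\in\M$ with $\tau(1-q)\le C\|x\|_1/\alpha$ and $\sup_i\|qT_i(x)q\|\le\alpha$.

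We say that $x_t\to x$ \emph{bilaterally almost uniformly} (b.a.u.) if for every $\varepsilon>0$ there is a projection $q\in\M$ with $\tau(1-q)<\varepsilon$ and $\|q(x_t-x)q\|\to0$.
\end{defn}

We need two classical results.

\begin{lem}[Cuculescu \cite{Cu}]\label{lem:cuc}
Let $\mathcal N$ be a von Neumann algebra with a normal faithful finite trace $\tilde\tau$, and let $\mathcal E_j$ be the trace-preserving conditional expectations onto an increasing sequence of von Neumann subalgebras. For every $y\in\mathcal N_+$ there is a projection $r\in\mathcal N$ such that $\tilde\tau(1-r)\le\tilde\tau(y)$ and $r\mathcal E_j(y)r\le r$ for all $j$.
\end{lem}

\begin{lem}[Choi \cite{Ch}]\label{lem:choi}
If $U$ is a unital positive linear map on a unital $C^*$-algebra, then $U(b)^{-1}\le U(b^{-1})$ for every positive invertible $b$.
\end{lem}

\subsection{Groups and multipliers}
Let $G$ be a countable group with identity $1$ and left regular representation $\lambda$, and let $\mathcal LG=\lambda(G)''$. For $x\in\mathcal LG$ put $\hat x=x\delta_1$ and $\tau(x)=\hat x(1)$. The matrix of $x$ is $(\hat x(ab^{-1}))_{a,b\in G}$, and $x\mapsto\hat x$ identifies $L_2(\mathcal LG)$ with $\ell_2(G)$. A \emph{polynomial} is an element $x$ with $\hat x$ finitely supported.

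A positive semidefinite kernel $k$ on $G\times G$ with bounded diagonal defines a normal positive map $(y_{ab})\mapsto(k(a,b)y_{ab})$ on $B(\ell_2(G))$, its \emph{Schur multiplier}. For hermitian kernels, and for the corresponding multipliers, we write $k\preceq k'$ if $k'-k$ is positive semidefinite. Thus $\Psi\preceq\Psi'$ implies $\Psi(y)\le\Psi'(y)$ for all $y\ge0$.

\begin{example}
(1) The word length of a free group has tree rank $1$: send $a$ to the vertex $a^{-1}$ of the Cayley tree. Our trees need not be locally finite.

(2) In a finitely generated right-angled Artin or Coxeter group, the word distance counts separating walls. The walls split into finitely many families of pairwise disjoint walls, and each family is dual to a tree. For right-angled Artin groups one sorts the walls by their labels; for Coxeter groups see \cite{DJ,Ja}. Hence these word lengths have finite tree rank.

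(3) By Fourier inversion, \eqref{eq:symbol} holds if $e^um(u)$ extends to a continuous integrable function on $\mathbb R$ whose Fourier transform is $O(|\theta|^{-3D-2})$. This applies to $e^{-u^2}$, to compactly supported functions of class $C^{3D+2}$, and to $(1-u^2)_+^\delta$ for $\delta\ge3D+1$.
\end{example}

\section{A noncommutative selection principle}\label{sec:select}

In this section $\M$ is a unital subalgebra of a $C^*$-algebra $\B$. No trace on $\B$ is assumed. Let $U_1,\dots,U_N$ be unital positive linear maps on $\B$, and let $R_1,\dots,R_N$ be positive trace-preserving linear maps on $\M$. We suppose that the following conditions hold for some $L\ge1$.
\begin{enumerate}
\item[$(\mathbf H_1)$] For every $k$ and $h\in\M_+$ there is $h'\in\M_+$ such that
\[
U_kh\le R_kh',\qquad\tau(h')\le L\tau(h).
\]
\item[$(\mathbf H_2)$] For all $k<i$ and $h\in\M_+$ there is $h'\in\M_+$ such that
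\[
U_kR_ih\le R_ih+R_kh',\qquad\tau(h')\le3^{k-i}\tau(h).
\]
\end{enumerate}
Put $V_0=\mathrm{id}$ and $V_k=U_1\cdots U_k$. A linear map $T$ on $\M$ is called \emph{symmetric} if it preserves adjoints and $\tau(T(x)y)=\tau(xT(y))$ for all $x,y\in\M$.

\begin{thm}\label{thm:select}
Assume $(\mathbf H_1)$ and $(\mathbf H_2)$. Let $T_{k,j}$, for $1\le k\le N$ and $1\le j\le n_k$, be symmetric maps on $\M$ such that $T_{k,j}h\le V_kh$ for all $h\in\M_+$. Then for every $x\in\M_+$ there is a projection $q\in\M$ with
\[
\tau(1-q)\le14L\,\tau(x),\qquad qT_{k,j}(x)q\le16q\quad\text{for all }k,j.
\]
\end{thm}

\subsection{Increasing sequences}
The square of an increasing sequence of operators need not be increasing. It can nevertheless be controlled by a martingale.

\begin{lem}\label{lem:mono}
Let $0=b_0\le b_1\le\dots\le b_n$ in $\M$. There is a projection $q\in\M$ such that $\tau(1-q)\le2\tau(b_n)$ and $\|b_jq\|\le1$ for all $j$.
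\end{lem}

\begin{proof}
Equip $\mathcal N=M_n\otimes\M$ with $\tilde\tau=\mathrm{Tr}\otimes\tau$, and put
\[
v=\sum_{i=1}^ne_{i1}\otimes(b_i-b_{i-1})^{1/2},\qquad p_j=\sum_{i\le j}e_{ii}\otimes1 .
\]
Then $v^*p_jv=e_{11}\otimes b_j$ and $\tilde\tau(vv^*)=\tau(b_n)$. The maps
\[
\mathcal E_j(y)=p_jyp_j+\sum_{i>j}(e_{ii}\otimes1)y(e_{ii}\otimes1)
\]
are the conditional expectations of an increasing filtration, and $p_jvv^*p_j\le\mathcal E_j(vv^*)$. Lemma \ref{lem:cuc} gives a projection $r$ with $\tilde\tau(1-r)\le\tau(b_n)$ and $\|v^*p_jr\|\le1$ for all $j$.

The right support of $(1-r)v$ has the form $e_{11}\otimes f$, with $\tau(f)\le\tilde\tau(1-r)$. Let $q=(1-f)\wedge\chi_{[0,1]}(b_n)$ and $\tilde q=e_{11}\otimes q$. Then $\tau(1-q)\le2\tau(b_n)$, $v\tilde q=rv\tilde q$ and $\|v\tilde q\|\le1$. Therefore $\|b_jq\|=\|v^*p_jr\,v\tilde q\|\le1$.
\end{proof}

\subsection{The selection}

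\begin{proof}[Proof of Theorem \ref{thm:select}]
\emph{Step 1: construction.} We define $h_N,\dots,h_1\in\M_+$ by downward induction, and write
\[
S_{N+1}=0,\qquad S_k=\sum_{i\ge k}R_ih_i .
\]
Suppose that $h_i$ is known for $i>k$. Put $b_{k,0}=1+S_{k+1}$, and for $j=1,\dots,n_k$ define successively
\[
\gamma_{k,j}=\chi_{(1,\infty)}\bigl(b_{k,j-1}^{-1}T_{k,j}(x)b_{k,j-1}^{-1}\bigr),\qquad
b_{k,j}=b_{k,j-1}+\gamma_{k,j}.
\]
Let $\Gamma_k=\sum_j\gamma_{k,j}$. Apply $(\mathbf H_1)$ to $\Gamma_k$ and $(\mathbf H_2)$ to each $h_i$ with $i>k$, and let $h_k$ be the sum of the elements $h'$ so obtained. Then
\begin{equation}\label{eq:super}
U_k(b_{k,n_k})=1+\sum_{i>k}U_kR_ih_i+U_k\Gamma_k\le1+S_k,
\end{equation}
and $\tau(h_k)\le L\tau(\Gamma_k)+\sum_{i>k}3^{k-i}\tau(h_i)$. Put $\sigma=\sum_k\tau(\Gamma_k)$. Summing over $k$ and using $\sum_{l\ge1}3^{-l}=1/2$, we get
\begin{equation}\label{eq:traceS}
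\tau(S_1)=\sum_k\tau(h_k)\le2L\sigma .
\end{equation}

\emph{Step 2: the estimate of $\sigma$.} If $b\ge1$ and $\gamma$ is a projection, then $c=b^{-1/2}\gamma b^{-1/2}$ lies between $0$ and $1$, so $c\le2(1-(1+c)^{-1})$. Multiplying on both sides by $b^{-1/2}$ gives
\[
b^{-1}\gamma b^{-1}\le2\bigl(b^{-1}-(b+\gamma)^{-1}\bigr).
\]
Hence the positive operators $g_{k,j}=b_{k,j-1}^{-1}\gamma_{k,j}b_{k,j-1}^{-1}$ satisfy
\[
\sum_jg_{k,j}\le2\bigl((1+S_{k+1})^{-1}-b_{k,n_k}^{-1}\bigr).
\]
By Lemma \ref{lem:choi} and \eqref{eq:super}, we have $U_k(b_{k,n_k}^{-1})\ge(1+S_k)^{-1}$. Since $V_k=V_{k-1}U_k$, it follows that
\[
\sum_jT_{k,j}(g_{k,j})\le V_k\Bigl(\sum_jg_{k,j}\Bigr)
\le2V_k\bigl((1+S_{k+1})^{-1}\bigr)-2V_{k-1}\bigl((1+S_k)^{-1}\bigr).
\]
The right-hand side telescopes in $k$, so $\sum_{k,j}T_{k,j}(g_{k,j})\le2$. This is an inequality between elements of $\M$. The definition of $\gamma_{k,j}$ gives $\tau(\gamma_{k,j})\le\tau(T_{k,j}(x)g_{k,j})$. By symmetry,
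\begin{equation}\label{eq:sigma}
\sigma\le\tau\Bigl(x\sum_{k,j}T_{k,j}(g_{k,j})\Bigr)\le2\tau(x).
\end{equation}

\emph{Step 3: the projection.} Let $q_1$ be the projection onto the intersection of the kernels of all the operators $\gamma_{k,j}b_{k,j-1}$. Then $\tau(1-q_1)\le\sigma$.

Apply Lemma \ref{lem:mono} to $S_{N+1}\le\dots\le S_1$ to obtain $q_2$. By \eqref{eq:traceS}, $\tau(1-q_2)\le4L\sigma$. Apply it also to the partial sums of all the $\gamma_{k,j}$, taken in the order of their construction, to obtain $q_3$ with $\tau(1-q_3)\le2\sigma$. By \eqref{eq:sigma}, the projection $q=q_1\wedge q_2\wedge q_3$ satisfies
\[
\tau(1-q)\le(3+4L)\sigma\le14L\tau(x).
\]

Fix $k,j$ and write $b=b_{k,j-1}$, $\gamma=\gamma_{k,j}$. The operator $b-1-S_{k+1}$ is a difference of two of the partial sums just considered. Thus $\|bq\|\le4$. Since $bq=(1-\gamma)bq$, we conclude that
\[
qT_{k,j}(x)q=qb(1-\gamma)\bigl(b^{-1}T_{k,j}(x)b^{-1}\bigr)(1-\gamma)bq\le qb^2q\le16q. \qedhere
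\]
\end{proof}

\section{Maximal inequalities}\label{sec:max}

From now on $\psi$ satisfies \eqref{eq:rank}, $\M=\mathcal LG$ and $\B=B(\ell_2(G))$. The letter $C$ denotes constants depending only on $D$. We write $\Delta(z,r)$ for the closed disc of center $z$ and radius $r$, and $dA$ for area measure.

\subsection{Kernels on products of trees}
Let $X=X_1\times\dots\times X_D$. For a base point $o\in X$ and $z=t+i\theta$ with $t\ge0$, define
\[
k_z^o(a,b)=\exp\bigl(-t\,d(a,b)-i\theta\,(d(o,a)-d(o,b))\bigr),\qquad
Q_z^o(f)=\sum_{a,b\in X}k_z^o(a,b)f(a)\overline{f(b)} .
\]
For $t>0$ put
\[
\kappa(z)=(1+2|\theta|/t)^{2D}.
\]

\begin{lem}\label{lem:kernel}
Let $f\in\ell_1(X)$ and $o,o'\in X$, and write $Q_z=Q_z^o(f)$. Then $Q_z\ge0$ for $\re z\ge0$. Moreover, the following hold for $\re z>0$.
\begin{enumerate}
\item We have
\[
\Bigl|\sum_{a,b}e^{-zd(a,b)}f(a)\overline{f(b)}\Bigr|\le\Bigl(\frac{|z|}{\re z}\Bigr)^D\,\frac{Q_z+Q_{\bar z}}2 .
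\]
\item If $0<r\le\frac12\re z$, then
\[
Q_z\le\frac{2^D}{\pi r^2}\int_{\Delta(z,r)}Q_{z'}\,dA(z').
\]
\item If $r>0$ and $|\zeta|\le r/8$, then
\[
Q_{r+\zeta}\le Q_r+\frac{C|\zeta|}{r^3}\int_{\Delta(r,r/2)}Q_{z'}\,dA(z').
\]
\item We have $Q_z^{o'}(f)\le\kappa(z)Q_z^o(f)$.
\end{enumerate}
\end{lem}

\begin{proof}
All kernels are bounded, so we may assume that $f$ is finitely supported. Let $[o,a]$ be the product of the segments $[o_i,a_i]$, and let $n(c)\le D$ be the number of coordinates in which $c$ differs from $o$. Consider the entire functions
\[
F_c(z)=\sum_{a:\,c\in[o,a]}e^{-zd(c,a)}f(a),\qquad c\in X,
\]
of which only finitely many are nonzero. In a single tree, $[o,a]\cap[o,b]$ is a segment $[o,p]$. Summing a geometric progression, we find for $w,w'\in\mathbb C$ that
\[
\sum_{c\in[o,p]}(1-ww')^{n(c)}w^{d(c,a)}(w')^{d(c,b)}=w^{d(p,a)}(w')^{d(p,b)}.
\]
Take $w=e^{-z}$ and $w'=\bar w$ or $w'=w$, and multiply over the $D$ coordinates. This yields
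\begin{align}
Q_z&=\sum_c(1-e^{-2\re z})^{n(c)}|F_c(z)|^2,\label{eq:fact}\\
\sum_{a,b}e^{-zd(a,b)}f(a)\overline{f(b)}&=\sum_c(1-e^{-2z})^{n(c)}F_c(z)\overline{F_c(\bar z)}.\notag
\end{align}
In particular $Q_z\ge0$. Assertion (1) follows from
\[
|1-e^{-2z}|=\Bigl|2z\int_0^1e^{-2zs}\,ds\Bigr|\le\frac{|z|}{\re z}(1-e^{-2\re z}).
\]

The weight $\beta_c(t)=(1-e^{-2t})^{n(c)}$ satisfies $0\le\beta_c'(t)\le D\beta_c(t)/t$. Hence $\beta_c(t)\le2^D\beta_c(t')$ whenever $t'\ge t/2$. Now (2) follows from \eqref{eq:fact} and the subharmonicity of $|F_c|^2$.

For (3), let $M_c$ be the mean of $|F_c|^2$ on $\Delta(r,r/2)$. The mean value inequality and Cauchy's estimates give $|F_c|^2+r^2|F_c'|^2\le CM_c$ on $\Delta(r,r/8)$. On this smaller disc the gradient of $\beta_c(\re z)|F_c(z)|^2$ is therefore at most
\[
\frac Cr\,\beta_c(r)M_c\le\frac C{r^3}\int_{\Delta(r,r/2)}\beta_c(\re z')|F_c(z')|^2\,dA(z').
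\]
Integrate from $r$ to $r+\zeta$ and sum over $c$.

For (4) it suffices to treat $D=1$, because inequalities between positive semidefinite kernels pass to tensor products. Let $o=c_0,\dots,c_n=o'$ be the geodesic. The terms of \eqref{eq:fact} with $c$ off this geodesic are the same for both base points. Put $w=e^{-z}$ and $u_j=\sum_a w^{d(c_j,a)}f(a)$, where the sum runs over those $a$ whose nearest point on the geodesic is $c_j$. Put $u_j=0$ for the other integers $j$. For the base points $o$ and $o'$, the remaining terms of \eqref{eq:fact} add up to
\[
(1-|w|^2)\sum_{l\in\mathbb Z}\Bigl|\sum_{j\ge l}w^{j-l}u_j\Bigr|^2
\qquad\text{and}\qquad
(1-|w|^2)\sum_{l\in\mathbb Z}\Bigl|\sum_{j\le l}w^{l-j}u_j\Bigr|^2,
\]
respectively. Here the indices $l\le0$ in the first sum, and $l\ge n$ in the second, account for the term of the base point. By Plancherel's theorem these are the means of $(1-|w|^2)|\sum_ju_je^{ij\phi}|^2$ against $|1-\bar we^{i\phi}|^{-2}$ and $|1-we^{i\phi}|^{-2}$, respectively. It remains to note that
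\[
\frac{|1-\bar we^{i\phi}|}{|1-we^{i\phi}|}\le1+\frac{|w-\bar w|}{1-|w|}\le1+\frac{2e^{-t}|\theta|}{1-e^{-t}}\le1+\frac{2|\theta|}t. \qedhere
\]
\end{proof}

We pull the kernels back to $G$ by $\iota$ and keep the same notation. Thus $d(a,b)=\psi(ab^{-1})$ is right invariant, and the lemma holds for $f\in\ell_1(G)$ and $o,o'\in G$.

Let $\Phi_z$ be the Schur multiplier on $\B$ with kernel $k_z^1$. These maps are normal, unital and positive, and $\Phi_z\Phi_{z'}=\Phi_{z+z'}$. For real $t$, the restriction of $\Phi_t$ to $\M$ is the trace-preserving map $P_t:\lambda(g)\mapsto e^{-t\psi(g)}\lambda(g)$. For a finite positive measure $\mu$ on $\{\re z>0\}$ we write
\[
\Phi_\mu=\int\Phi_z\,d\mu(z),\qquad\|\mu\|_\kappa=\int\kappa(z)\,d\mu(z).
\]

\subsection{Domination by Markov operators}
Let $\rho(v)=(1+|v|)^{-2D-2}$. Let $Z$ be a complex random variable whose density at $u+iv$ is proportional to $\chi_{[2,9]}(u)\rho(v)$. Then $\E|Z|\le10$ and $\E|Z|^{2D}\le C$. The dominating operators are the averages
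\[
A_t=\E\,\Phi_{tZ},\qquad t>0 .
\]
We also denote by $T_s$ the Schur multiplier with kernel $m(s\,d(a,b))$.

\begin{prop}\label{prop:dom}
Let $m$ be real-valued and satisfy \eqref{eq:symbol} with $K=1$. If $4t\le s\le8t$, $\re\zeta\ge0$ and $|\zeta|\le t$, then
\[
\pm T_s\preceq C\,\Phi_\zeta A_t .
\]
\end{prop}

\begin{proof}
Fix a finitely supported $f$ and write $Q_z=Q_z^1(f)$. Let $\tilde\nu$ be the average of $|\nu|$ and its reflection. It satisfies the same bound as $|\nu|$. Apply Lemma \ref{lem:kernel}(1), and then Lemma \ref{lem:kernel}(2) with radius $t$:
\begin{align*}
\Bigl|\sum_{a,b}m(s\,d(a,b))f(a)\overline{f(b)}\Bigr|
&\le\int_{\mathbb R}(1+|\theta|)^DQ_{s(1+i\theta)}\,d\tilde\nu(\theta)\\
&\le C\int_3^9\!\int_{\mathbb R}Q_{t(u+iv)}\int_{|\theta-vt/s|\le1/4}(1+|\theta|)^D\,d\tilde\nu(\theta)\,dv\,du\\
&\le C\int_3^9\!\int_{\mathbb R}Q_{t(u+iv)}\,\rho(v)\,dv\,du .
\end{align*}
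On the other hand, the quadratic form of the kernel of $\Phi_\zeta A_t$ is $\E Q_{t(Z+\zeta/t)}$. Since $0\le\re\zeta/t\le1$ and $|\im\zeta/t|\le1$, the density of $Z+\zeta/t$ is at least $C^{-1}\chi_{[3,9]}(u)\rho(v)$. The assertion follows.
\end{proof}

In particular, $T_s$ is a difference of two normal positive maps on $\B$. It restricts to the Fourier multiplier of Theorem \ref{thm:main} on $\M$. This restriction is symmetric because $\psi(g^{-1})=\psi(g)$, so it extends boundedly to $L_1(\M)$ by duality. The boundedness also holds for complex $m$, since $\re m$ and $\im m$ satisfy \eqref{eq:symbol} with the same $K$.

We next show that a small-scale average has little effect on a large-scale Poisson mean.

\begin{lem}\label{lem:reg}
For $0<t\le r$ there is a positive measure $\mu$ such that
\[
A_t\Phi_r\preceq\Phi_r+\Phi_\mu,\qquad\|\mu\|_\kappa\le Ct/r .
\]
\end{lem}

\begin{proof}
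We have $A_t\Phi_r-\Phi_r=\E(\Phi_{r+tZ}-\Phi_r)$. By Lemma \ref{lem:kernel}(3), the contribution of the event $|tZ|\le r/8$ is dominated by $\Phi_{\mu_1}$, where $\mu_1$ is a uniform measure on $\Delta(r,r/2)$ of mass $Ct/r$. On this disc $\kappa\le3^{2D}$.

The contribution of the complementary event is dominated by $\Phi_{\mu_2}$, where $\mu_2$ is the distribution of $r+tZ$ restricted to that event. There $\kappa(r+tZ)\le(10t|Z|/r)^{2D}$, so $\|\mu_2\|_\kappa\le C(t/r)^{2D}\le Ct/r$. Take $\mu=\mu_1+\mu_2$.
\end{proof}

\subsection{Majorants in the group algebra}
The following proposition brings us back from $\B$ to $\M$.

\begin{prop}\label{prop:maj}
Let $\|\mu\|_\kappa<\infty$ and $h\in\M_+$. There is $h'\in\M_+$ such that
\[
\Phi_\mu(h)\le h',\qquad\tau(h')\le2\|\mu\|_\kappa\,\tau(h).
\]
\end{prop}

It rests on two lemmas. The first one replaces the symmetry of $P_t$ when $z$ is not real.

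\begin{lem}\label{lem:recip}
For $x,y\in\M$ and $\re z>0$,
\[
\langle\Phi_z(xx^*)\hat y,\hat y\rangle\le\kappa(z)\,\langle\Phi_{\bar z}(yy^*)\hat x,\hat x\rangle .
\]
\end{lem}

\begin{proof}
For $\xi\in\ell_2(G)$, let $r_\xi$ be the rank one operator with matrix $(\xi(a)\overline{\xi(b)})_{a,b}$. If $\eta\in\ell_2(G)$, the pointwise product $\xi\bar\eta$ lies in $\ell_1(G)$ and $\langle\Phi_z(r_\xi)\eta,\eta\rangle=Q_z^1(\xi\bar\eta)$. Now $xx^*=\sum_{c\in G}r_{x\delta_c}$ strongly, and $(x\delta_c)(a)=\hat x(ac^{-1})$. By normality,
\begin{equation}\label{eq:expand}
\langle\Phi_z(xx^*)\hat y,\hat y\rangle=\sum_{c\in G}Q_z^1\bigl(\hat x(\cdot\,c^{-1})\,\overline{\hat y}\bigr).
\end{equation}
Right invariance gives $k_z^1(ac,bc)=k_z^{c^{-1}}(a,b)$. Using Lemma \ref{lem:kernel}(4) and the identity $Q^1_z(f)=Q^1_{\bar z}(\bar f)$, we see that the term of index $c$ equals
\[
Q_z^{c^{-1}}\bigl(\hat x\,\overline{\hat y(\cdot\,c)}\bigr)
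\le\kappa(z)\,Q_z^{1}\bigl(\hat x\,\overline{\hat y(\cdot\,c)}\bigr)
=\kappa(z)\,Q_{\bar z}^{1}\bigl(\hat y(\cdot\,c)\,\overline{\hat x}\bigr).
\]
Sum over $c$, and use \eqref{eq:expand} with $x,y$ interchanged and $z$ replaced by $\bar z$.
\end{proof}

\begin{lem}\label{lem:HB}
Let $Y\in\B_+$ and $\beta\ge0$. Suppose that $\sum_n\langle Y\hat y_n,\hat y_n\rangle\le\beta$ for every finite family $(y_n)$ in $\M$ with $\sum_ny_ny_n^*\le1$. Then
\[
\inf\{\tau(h'):h'\in\M,\ h'\ge Y\}\le\beta .
\]
\end{lem}

\begin{proof}
For selfadjoint $W\in\B$ put $\pi(W)=\inf\{\tau(h'):h'\in\M,\ h'\ge W\}$. This is a finite sublinear functional. It is nonpositive on $-\B_+$ and equals $\tau$ on the selfadjoint part of $\M$. By the Hahn--Banach theorem there is a real linear functional $\omega\le\pi$ with $\omega(Y)=\pi(Y)$. Its complexification is a state on $\B$ which extends $\tau$.

The finite convex combinations $\varphi$ of vector states are weak$^*$ dense in the state space of $\B$. Thus $(\tau,\pi(Y))$ lies in the weak closure of the convex set of the pairs $(\varphi|_\M,\varphi(Y))$ in $\M_*\oplus\mathbb C$, and hence in its norm closure. Given $\varepsilon>0$, we therefore find finitely many $\xi_n\in L_2(\M)=\ell_2(G)$ such that $a=\sum_n\xi_n\xi_n^*\in L_1(\M)$ satisfies
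\[
\tau(a)=1,\qquad\|a-1\|_1<\varepsilon,\qquad\sum_n\langle Y\xi_n,\xi_n\rangle>\pi(Y)-\varepsilon .
\]
Put $y_n=\max(a,1)^{-1/2}\xi_n$. Then $\sum_ny_ny_n^*=\min(a,1)\le1$, so $y_n\in\M$. Moreover,
\[
\sum_n\|\xi_n-y_n\|_2^2=\tau\bigl((a^{1/2}-1)_+^2\bigr)\le\|a-1\|_1<\varepsilon .
\]
Hence $\pi(Y)\le\beta+\varepsilon+2\|Y\|\sqrt\varepsilon$. Let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:maj}]
We may assume that $h$ and $\mu$ are nonzero. Let $x=h^{1/2}$ and $\sum_ny_ny_n^*\le1$. Since $\Phi_{\bar z}$ is positive and unital, Lemma \ref{lem:recip} gives
\[
\sum_n\langle\Phi_z(h)\hat y_n,\hat y_n\rangle\le\kappa(z)\Bigl\langle\Phi_{\bar z}\Bigl(\sum_ny_ny_n^*\Bigr)\hat x,\hat x\Bigr\rangle\le\kappa(z)\tau(h).
\]
Integrate against $\mu$, and apply Lemma \ref{lem:HB} to $Y=\Phi_\mu(h)$ with $\beta=\|\mu\|_\kappa\tau(h)>0$.
\end{proof}

\subsection{The weak type inequality for polynomials}

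\begin{prop}\label{prop:poly}
Let $m$ satisfy \eqref{eq:symbol}. For every polynomial $x$ and every $\alpha>0$ there is a projection $q\in\M$ such that
\[
\tau(1-q)\le CK\|x\|_1/\alpha,\qquad\sup_{s>0}\|qT_s(x)q\|\le\alpha .
\]
\end{prop}

\begin{proof}
The set $\{T_sx:s>0\}$ is bounded in a finite-dimensional space, so it has a finite $\alpha/2$-net for the operator norm. It is therefore enough to prove the assertion for $s$ in a finite set $F$ and for all $x\in\M$, with a constant independent of $F$. By linear decomposition and homogeneity, we may assume that $x\ge0$, that $m$ is real and that $K=1$.

Let $\Lambda=2^\ell\ge32$, with $\ell$ to be fixed in terms of $D$. Split $F$ into $\ell$ classes according to the residue of $\lfloor\log_2s\rfloor$ modulo $\ell$. It suffices to treat one class. Thus we assume that
\[
F\subset\bigcup_{k=1}^N[4t_k,8t_k],\qquad t_k=\Lambda^kt_0 .
\]
We check the hypotheses of Theorem \ref{thm:select} for $U_k=A_{t_k}$ and $R_k=P_{t_k}$.

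\emph{Condition $(\mathbf H_1)$.} We have $U_k=\Phi_{t_k}\Phi_\mu$, where $\mu$ is the distribution of $t_k(Z-1)$. Here $\|\mu\|_\kappa\le\E(1+2|\im Z|)^{2D}\le C$. Proposition \ref{prop:maj} and the positivity of $\Phi_{t_k}$ give $(\mathbf H_1)$ with $L$ depending only on $D$.

\emph{Condition $(\mathbf H_2)$.} Let $k<i$ and $r=t_i-t_k$, so that $r\ge t_i/2\ge t_k$. Take $\mu$ from Lemma \ref{lem:reg} with $t=t_k$, and $h'$ from Proposition \ref{prop:maj}. Then
\[
U_kR_ih=\Phi_{t_k}A_{t_k}\Phi_rh\le\Phi_{t_k}(\Phi_rh+h')=R_ih+R_kh',
\]
and $\tau(h')\le C_0\Lambda^{k-i}\tau(h)$, where $C_0\ge1$ depends only on $D$. We now fix $\Lambda\ge3C_0$. Then $C_0\Lambda^{k-i}\le3^{k-i}$, as required.

\emph{Domination.} Let $Z_1,Z_2,\dots$ be independent copies of $Z$, and put $\zeta=\sum_{1\le j<k}t_jZ_j$. By the semigroup property, $V_k=\E\,\Phi_\zeta A_{t_k}$. Since $\E|\zeta|\le10t_k/(\Lambda-1)$, the event $|\zeta|\le t_k$ has probability at least $1/2$. Averaging Proposition \ref{prop:dom} over this event gives
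\[
\pm T_s\preceq C_1V_k,\qquad4t_k\le s\le8t_k,
\]
with $C_1$ depending only on $D$.

Apply Theorem \ref{thm:select} to the maps $\pm T_s/C_1$, $s\in F$, and to the element $16C_1x/\alpha$. We obtain a projection $q$ with $\tau(1-q)\le C\tau(x)/\alpha$ and $\pm qT_s(x)q\le\alpha q$ for all $s\in F$.
\end{proof}

\section{Individual convergence theorems}\label{sec:conv}

We now pass from polynomials to $L_1$. A single approximation gives both the maximal inequality and the convergence.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:free}]
The boundedness of $T_t$ on $L_1(\M)$ was noted after Proposition \ref{prop:dom}. Let $x\in L_1(\M)$ and $\alpha>0$. By density we can write $x=\sum_{n\ge1}x_n$, where the $x_n$ are polynomials with $\|x_n\|_1\le5\cdot4^{-n}\|x\|_1$. Put $T_0=m(0)\,\mathrm{id}$. Each function $t\mapsto T_tx_n$ is continuous on $[0,\infty)$ for the operator norm. Proposition \ref{prop:poly} provides projections $q_n$ with
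\[
\tau(1-q_n)\le CK2^{-n}\|x\|_1/\alpha,\qquad\sup_{t\ge0}\|q_nT_t(x_n)q_n\|\le2^{-n}\alpha .
\]
Let $q=\bigwedge_nq_n$. Then $\tau(1-q)\le CK\|x\|_1/\alpha$, and
\[
qT_t(x)q=\sum_{n\ge1}qT_t(x_n)q\qquad\text{in }L_1(\M).
\]
The series also converges in operator norm, uniformly in $t\ge0$, and its sum has norm at most $\alpha$. This is the weak type inequality. The sum is moreover norm continuous in $t$, so
\[
\lim_{t\to0}\|q(T_tx-m(0)x)q\|=0 .
\]
Since $\alpha$ can be taken arbitrarily large, $T_tx\to m(0)x$ b.a.u.
\end{proof}

We finally consider the free Ornstein--Uhlenbeck semigroup (see \cite{Bi}). Let $\mathcal S$ be the von Neumann algebra generated by a finite or countable free family $(s_i)_{i\in I}$ of standard semicircular elements. Let $H_k$ be the Chebyshev polynomials given by $H_0=1$, $H_1(s)=s$ and $sH_k=H_{k+1}+H_{k-1}$. Together with $1$, the products
\begin{equation}\label{eq:wick}
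H_{k_1}(s_{i_1})\cdots H_{k_r}(s_{i_r}),\qquad k_j\ge1,\quad i_j\ne i_{j+1},
\end{equation}
form an orthonormal basis of $L_2(\mathcal S)$. The semigroup $O_t$ fixes $1$ and multiplies \eqref{eq:wick} by $e^{-t(k_1+\dots+k_r)}$.

\begin{thm}\label{thm:OU}
The family $(O_t)_{t>0}$ is of weak type $(1,1)$ with a constant independent of $I$. For every $x\in L_1(\mathcal S)$ we have $O_tx\to x$ b.a.u.\ as $t\to0$.
\end{thm}

\begin{proof}
We use the standard central limit model. Let $\mathbb F$ be free on generators $g_{i,j}$, where $i\in I$ and $j\ge1$. Let $w_{i,k}^{(n)}$ be $(2n)^{-k/2}$ times the sum of $\lambda(g)$ over the reduced words $g$ of length $k$ in $g_{i,1}^{\pm1},\dots,g_{i,n}^{\pm1}$. By Kesten's formula, $\|w_{i,1}^{(n)}\|=2\sqrt{1-1/(2n)}$. Also
\[
w_{i,1}^{(n)}w_{i,k}^{(n)}=w_{i,k+1}^{(n)}+c_{n,k}w_{i,k-1}^{(n)},
\]
where $c_{n,1}=1$ and $c_{n,k}=1-1/(2n)$ for $k\ge2$.

In a tracial ultrapower $\widetilde\M$ of $\mathcal L\mathbb F$, let $s_i$ be the class of $(w_{i,1}^{(n)})_n$. The recurrence shows that $(w_{i,k}^{(n)})_n$ represents $H_k(s_i)$. Each product \eqref{eq:wick} is then represented by sums of words of length exactly $k_1+\dots+k_r$. In particular it has trace zero, so the $s_i$ form a free semicircular family. We may thus regard $\mathcal S$ as a subalgebra of $\widetilde\M$. The ultrapower of $P_t$ agrees with $O_t$ on the products \eqref{eq:wick}, and hence on $\mathcal S$ by $L_2$-continuity.

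Let $x\in\mathcal S_+$ and $\alpha>0$. Applying Theorem \ref{thm:free} to a representing sequence of $x$, we obtain a projection $\tilde q\in\widetilde\M$ with
\[
\tau(1-\tilde q)\le C\|x\|_1/\alpha,\qquad\|O_t(x)^{1/2}\tilde q\|^2\le\alpha\quad(t>0).
\]
Let $a$ be the conditional expectation of $\tilde q$ onto $\mathcal S$. Then $\|O_t(x)^{1/2}a\|^2\le\alpha$. The projection $q=\chi_{[1/2,1]}(a)\in\mathcal S$ therefore satisfies
\[
\tau(1-q)\le2\tau(1-a)\le2C\|x\|_1/\alpha,\qquad\|qO_t(x)q\|\le4\alpha\quad(t>0).
\]
By linear decomposition the weak type inequality holds for all $x\in\mathcal S$. The preceding proof, applied with polynomials in the $s_i$, extends it to $L_1(\mathcal S)$ and gives the convergence.
\end{proof}

All the convergence statements above are bilateral, and we make no claim about one-sided almost uniform convergence on $L_1$. Nor have we optimized the decay in \eqref{eq:symbol}. On free groups our theorem covers Bochner--Riesz means of order $\delta\ge4$, whereas these means are uniformly completely bounded as soon as $\delta>1$ \cite{MS}.

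\begin{question}
Are the Bochner--Riesz means on $\mathcal L\mathbb F_2$ of weak type $(1,1)$ for every $\delta>1$?
\end{question}

\end{document}
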